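\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{nota}{Notation}
\newtheorem{exa}{Example}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}

\title[Non-linearizable automorphisms of finite order]
{Plane bundles and non-linearizable automorphisms of every finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it 2020 Mathematics Subject Classification}: 14R20, 14R10, 14R25.\\
\mbox{\hspace{11pt}}{\it Key words}: linearization problem, reflection,
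form of affine space, algebraic fiber bundle, locally nilpotent derivation.}

\begin{document}

\begin{abstract}
For every $m\ge 2$ we construct a polynomial automorphism of $\A^4_\C$
of order $m$ which fixes a coordinate hyperplane pointwise and is not
conjugate to a linear one. We also obtain non-linearizable actions on
$\A^4_\C$ of all non-trivial finite subgroups of $\GL_2(\C)$, and on
$\A^N_\C$, $N\ge 4$, of all non-trivial finite abelian groups of rank
less than $N$. For every finite Galois extension $L/k$ in characteristic
zero we find a $k$-form of $\A^4$ whose splitting fields are exactly the
extensions of $L$.

All the examples come from one family of $\A^2$-bundles over the
punctured plane. These bundles are trivial, but no coordinate system on
the total space respects their symmetries. As a consequence, a
non-trivial flat family of affine planes over $\A^2_\C$ can become
trivial on a cyclic cover of the base.
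\end{abstract}

\maketitle

In \cite{KZ2} Kaliman and Zaidenberg attached to each V\'en\'ereau
polynomial
$$v_n=y+x^n(xz+y(yu+z^2))$$
an $\A^2_\C$-bundle over $\A^2_\C\setminus\{0\}$, whose triviality is
equivalent to $v_n$ being a variable over $\C[x]$. They trivialized it
for $n\ge 3$. The case $n=2$ was settled by Lewis \cite{Le}, and Blanc
and Poloni \cite{BP} continued the study of such bundles. The case $n=1$
is not decided here. We show instead that bundles of this kind answer, in
dimension four, the following general questions.

\smallskip

$\bullet$ Is every automorphism of $\A^N_\C$ of finite order conjugate
to a linear one?

\smallskip

$\bullet$ Is every form of $\A^N$ over a field of characteristic zero
trivial?

\smallskip

$\bullet$ Is every flat family of affine planes over $\A^2_\C$ trivial,
as the Dolgachev--Weisfeiler Conjecture \cite{DW} predicts?

\smallskip

\noindent
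The first two questions are discussed in \cite{Kr}, and the third one
motivates \cite{KZ2} and \cite{BP}. The answers are affirmative for
$N\le 2$ \cite{Ka1, Ka2} and for families of planes over a line
\cite{Sa, BCW}. Non-linearizable actions of non-commutative groups have
been known since the work of Schwarz \cite{Sch}; for instance, $S_3$ has
one on $\A^4_\C$ \cite{FM}. They come from equivariant vector bundles
over representations, and for a commutative group all such bundles are
trivial \cite{MMP}. The recent counterexample to cancellation \cite{OA}
(see also \cite{ADWW}) is a fourfold $X\not\simeq\A^4_\C$ with
$X\times\A^1_\C\simeq\A^5_\C$. It yields non-trivial families with fiber
$\A^3_\C$, and finite order automorphisms of $\A^5_\C$ which are
non-linearizable because their fixed locus is $X$. Our examples start one
dimension lower, and the obstruction does not come from the fixed locus.

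\begin{thm}\label{groups}
Let $G\subset\GL_r(\C)$ be a finite group and let $m\ge1$. Suppose that
one of the following holds:
\begin{enumerate}
\item[($i$)] $r=2$ and $G$ contains a non-scalar matrix;
\item[($ii$)] $G$ has a non-trivial character $G\to\C^*$ which is
trivial on the scalar matrices in $G$.
\end{enumerate}
Then $G\times\Z/m\Z$ has a faithful action on $\A^{r+2}_\C$ whose
restriction to $G$ is not linearizable. In case $(i)$ these actions give
infinitely many conjugacy classes of subgroups of $\Aut(\A^4_\C)$.
\end{thm}

Taking $G$ diagonal, we see that for $N\ge4$ every non-trivial finite
abelian group with at most $N-1$ generators acts non-linearizably on
$\A^N_\C$. In particular, every $\A^N_\C$ with $N\ge4$ has
non-linearizable automorphisms of all orders $m\ge2$. In dimension four
they can even be reflections.

\begin{thm}\label{refl}
For every $m\ge2$ there is a non-linearizable automorphism of $\A^4_\C$
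of order $m$ whose fixed locus is a coordinate hyperplane.
\end{thm}

The quotient by such a reflection gives a negative answer to the third
question (see Corollary \ref{dw} below). For the second one we have the
following result.

\begin{thm}\label{forms}
Let $L/k$ be a non-trivial finite Galois extension in characteristic
zero, and let $N\ge4$. There is an affine $k$-variety $X$ such that, for
any field $k'\supseteq k$, one has $X_{k'}\simeq\A^N_{k'}$ if and only if
$L$ embeds in $k'$ over $k$. For $N=4$ there are infinitely many pairwise
non-isomorphic such varieties.
\end{thm}

The proofs have two parts. We modify the trivial bundle
$\A^2\times\A^2\to\A^2$ over $n$ lines through the origin, and show in
Proposition \ref{triv} that the result is again trivial. The
trivialization starts with the choice of one of the lines. In Proposition
\ref{key} we show that such a choice is unavoidable: every coordinate
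system on the total space singles out one of the lines. Hence a group
which permutes the lines and fixes none of them cannot act linearly.

The first part uses affine modifications \cite{KZ1}, and straightens
their centers by lifting automorphisms of the special fiber, in the
spirit of \cite{Sa}. In the second part we pass from a locally nilpotent
derivation to its principal part and study its kernel. This method is due
to Makar-Limanov, Kaliman and Derksen \cite{ML, KML, De}, and is also
used in \cite{OA}. The estimate of partial derivatives by a Jacobian
follows an idea of Shestakov and Umirbaev \cite{SU}. We need only the
basic properties of locally nilpotent derivations, for which see
\cite{Fr}.

\begin{nota}\label{n1}
Let $k$ be a field of characteristic zero, $R=k[x,y]$ and $K=k(x,y)$. We
fix integers $n\ge3$ and $d\ge2n$. For $i=1,\dots,n$ we fix a basis
$(p_i,q_i)$ of the space $\langle x,y\rangle$ of linear forms in $x,y$,
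and a basis $(s_i,t_i)$ of $\langle z,u\rangle$. We assume that the $p_i$
are pairwise non-proportional, and so are the $s_i$. Put
\begin{equation}\label{xieta}
\xi_i=\frac{t_i+s_i^d}{p_i},\qquad
\eta_i=\frac{s_i+q_i\xi_i}{p_i},
\end{equation}
so that
\begin{equation}\label{inv}
s_i=p_i\eta_i-q_i\xi_i,\qquad t_i=p_i\xi_i-s_i^d .
\end{equation}
Further, put
$$\Pi=p_1\cdots p_n,\qquad R_i=R[\,p_j^{-1}: j\ne i\,],\qquad
B=\bigcap_{i=1}^nR_i[\xi_i,\eta_i].$$
Then $R[z,u]\subset B\subset R[\Pi^{-1}][z,u]$. The open sets
$\Spec R_i$ cover the punctured plane, and $B$ is the ring of regular
functions on the $\A^2$-bundle with local trivializations
$(\xi_i,\eta_i)$.

We give $x,y$ the weight $1$ and $z,u$ the weight $0$, so that $\xi_i$
and $\eta_i$ are homogeneous of weight $-1$. A pair
$\zeta=(\zeta_1,\zeta_2)$ of homogeneous elements of $K[z,u]$ is called a
\emph{frame} if $K[\zeta_1,\zeta_2]=K[z,u]$ and the $\zeta_j$ have no
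terms of degree $0,2,3,\dots,d-1$ in $z,u$. A frame is \emph{negative} if
its weights $-e_1,-e_2$ satisfy $1\le e_j\le d$.
\end{nota}

\begin{lem}\label{straight}
Let $(p,q)$ be a basis of $\langle x,y\rangle$ and let $O=R_{(p)}$. Let
$\zeta$ be a negative frame and $(f,g)$ a frame with $O[f,g]=O[\zeta]$.
Then there is a negative frame $\zeta'$, with the same weights as $\zeta$
up to order, such that $R[\zeta']=R[\zeta]$ and
\begin{equation}\label{lin}
f\equiv c\zeta_1',\qquad g\equiv c'\zeta_1'+c''\zeta_2'
\pmod{pO[\zeta]},
\end{equation}
where $c,c',c''\in k[q,q^{-1}]$ and $cc''\neq0$.
\end{lem}

\begin{proof}
As polynomials in $\zeta$, the elements $f,g$ again have no terms of
degree $0,2,\dots,d-1$. Their reductions modulo $p$ define an
automorphism $\Phi$ of the plane over $O/pO=k(q)$. Let $\Lambda$ be its
linear part and $\Psi=\Lambda^{-1}\circ\Phi$. The $j$th component of
$\Psi$, and that of $\Psi^{-1}$, is homogeneous of weight $-e_j$. Hence
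it has the form
$$\zeta_j+\sum_{\alpha+\beta\ge d}c_{\alpha\beta}\,
q^{\alpha e_1+\beta e_2-e_j}\,\zeta_1^\alpha\zeta_2^\beta,
\qquad c_{\alpha\beta}\in k .$$
Here $\alpha e_1+\beta e_2-e_j\ge d-e_j\ge0$. So $\Psi$ is an
automorphism over the subring $k[q]$ of $R$. Replacing $\zeta$ by the
frame $\Psi(\zeta)$, we may assume that $f$ and $g$ are linear in $\zeta$
modulo $p$.

If $f$ has weight $e$, then
$f\equiv c_1q^{e+e_1}\zeta_1+c_2q^{e+e_2}\zeta_2$ with $c_j\in k$ not
both zero. Number the $\zeta_j$ so that $c_1\ne0$ and either $c_2=0$ or
$e_1\le e_2$. Then
$\zeta'=\bigl(\zeta_1+(c_2/c_1)q^{e_2-e_1}\zeta_2,\ \zeta_2\bigr)$ has
the required properties.
\end{proof}

\begin{prop}\label{triv}
We have $B=R[\zeta_1,\zeta_2]$, where $\zeta$ is a negative frame with
$e_1+e_2=2n$. The Jacobian of $\zeta$ with respect to $z,u$ is a non-zero
constant multiple of $\Pi^{-2}$.
\end{prop}

\begin{proof}
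In the setting of Lemma \ref{straight}, consider the frame
$\zeta''=(\zeta_1'/p,\zeta_2')$. The rings $R[\zeta'']$ and $R[\zeta]$
coincide after inverting $p$, and by (\ref{lin})
$$O[\zeta'']=O[\zeta][\zeta'_1/p]=O[\zeta][f/p]=O[f/p,\,g].$$
The passage from $\zeta$ to $\zeta''$ increases one of the $e_j$ by $1$,
and divides the Jacobian by a constant multiple of $p$.

We start with the negative frame $(\xi_1,\eta_1)$. It has $e_1=e_2=1$,
and its Jacobian is a constant multiple of $p_1^{-2}$. For $i=2,\dots,n$
in turn we perform the above step twice with $p=p_i$. When we reach the
index $i$ we have $O[\zeta]=O[z,u]$. Taking first
$(f,g)=(t_i+s_i^d,\,s_i)$ we pass to $O[\xi_i,s_i]$. Taking next
$(f,g)=(s_i+q_i\xi_i,\,\xi_i)$ we pass to $O[\xi_i,\eta_i]$. All the
frames $\zeta$ obtained are negative, because $e_1+e_2\le2n\le d$.

For the last frame $\zeta$, the free $R_i$-modules $R_i[\zeta]$ and
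$R_i[\xi_i,\eta_i]$ have the same localization at every height one prime
of $R_i$. So they are equal, and $B=\bigcap_iR_i[\zeta]=R[\zeta]$.
\end{proof}

To treat higher dimensions at the same time, we allow a base change.

\begin{nota}\label{n2}
Let $S=k[x_1,\dots,x_r]$. We identify $x$ and $y$ with two coprime forms
in $S$ of the same degree $b\ge1$, and assume from now on that
\begin{equation}\label{hyp}
x_1\cdots x_r\ \text{ divides }\ xy
\qquad\text{and}\qquad d\ge2(2b+1)(n+1).
\end{equation}
The ring $C=S[\zeta_1,\zeta_2]$ generated by $S$ and $B$ is a polynomial
ring in $N=r+2$ variables. The \emph{basic case} is $(x,y)=(x_1,x_2)$,
where $r=2$, $b=1$ and $C=B$.

We have $S[z,u]\subset C$ and $C[\Pi^{-1}]=S[\Pi^{-1}][z,u]$. The latter
ring has two gradings: by the weight, where each $x_j$ has weight $1/b$,
and by the degree in $z,u$. The subring $C$ is graded by the weight. For
$f\neq0$ we let $\ord f$ be the least weight of a non-zero component of
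$f$. The \emph{principal part} $\hat f$ is the part of highest degree in
$z,u$ of that component.
\end{nota}

\begin{lem}\label{poles}
Let $S_i=S[\,p_j^{-1}:j\ne i\,]$. For every non-zero $f\in C$ and every
$i$ we have $\hat f\in S_i[s_i,\,t_i,\,s_i^d/p_i^2]$.
\end{lem}

\begin{proof}
We may assume that $f$ is homogeneous for the weight. Adding a constant
multiple of $p_i$ to $q_i$ adds the same multiple of $\xi_i$ to $\eta_i$.
So we may also assume that $q_i$ is proportional to some $p_j$, and hence
is a unit in $S_i$. We drop the index $i$ from $p,q,s,t,\xi,\eta$. By
(\ref{inv}),
$$f\in S_i[\xi,\eta]=S_i[s,\eta]\qquad\text{and}\qquad
s^d+q^{-1}ps+t-q^{-1}p^2\eta=0 .$$
Therefore $f$ is an $S_i$-linear combination of the products
$s^\alpha t^\beta\eta^\gamma$ with $0\le\alpha<d$. The part of highest
degree of such a product is $(q/p^2)^\gamma s^{\alpha+d\gamma}t^\beta$.
These involve pairwise distinct monomials in $s,t$, so they cannot
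cancel, and the assertion follows.
\end{proof}

The next result is the obstruction on which all three theorems rest.

\begin{prop}\label{key}
Let $f\in C$ be a non-zero element with $\ord f<0$ which is annihilated
by a non-zero locally nilpotent derivation $\partial$ of $C$. Then one of
the forms $s_i$ divides $\hat f$ in $(\Frac S)[z,u]$ with multiplicity
greater than $\frac12\deg_{z,u}\hat f$.
\end{prop}

\begin{proof}
We may assume that $k$ is algebraically closed.

\smallskip

{\it Step 1: the principal part of $\partial$.}
The principal parts of the elements of $C$ span a subalgebra $\hat C$ with
$S[z,u]\subset\hat C\subset C[\Pi^{-1}]$. The extension of $\partial$ to
$C[\Pi^{-1}]$ is a finite sum of bihomogeneous derivations. Among the
summands of least weight, let $\hat\partial$ be the one of highest
degree. For every non-zero $g\in C$, the element $\hat\partial\hat g$ is
either zero or the principal part of $\partial g$. Hence $\hat\partial$
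is a non-zero locally nilpotent derivation of $\hat C$, and
$\hat\partial\hat f=0$.

A locally nilpotent derivation of a polynomial ring has zero divergence.
By Proposition \ref{triv}, this means that $\partial$ preserves the form
$$\Omega=\Pi^{-2}\,dx_1\wedge\dots\wedge dx_r\wedge dz\wedge du .$$
Since $\Omega$ is bihomogeneous, $\hat\partial$ preserves it too.

\smallskip

{\it Step 2: degree estimates.}
Let $F$ be the fraction field of the kernel of $\hat\partial$ in
$\hat C$. There is an element $\theta$ such that
$\hat C\subset F[\theta]$, $\Frac C=F(\theta)$ and
$\hat\partial=d/d\theta$. Denote by $\delta$ the degree in $\theta$. Fix
a transcendence basis $f_1,\dots,f_{N-1}$ of $F$ over $k$. For non-zero
$g_1,\dots,g_N\in F[\theta]$, let $J(g_1,\dots,g_N)\in F[\theta]$ be
their Jacobian with respect to $\theta,f_1,\dots,f_{N-1}$. The derivations
$\partial/\partial f_j$ do not increase $\delta$, and $d/d\theta$
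decreases it. So
\begin{equation}\label{jac}
\delta\bigl(J(g_1,\dots,g_N)\bigr)<\delta(g_1)+\dots+\delta(g_N).
\end{equation}
The invariance of $\Omega$ says that $J_0=J(x_1,\dots,x_r,z,u)$ belongs
to $\Pi^2F^*$.

Put $D=\max(\delta(x),\delta(y))$ and $E=\max(\delta(z),\delta(u))$. By
(\ref{hyp}) we have $\sum_j\delta(x_j)\le2D$. All the $p_i$, with at most
one exception, have $\delta(p_i)=D$. As $n\ge3$, it follows that
$\delta(J_0)\ge4D$. Now (\ref{jac}) gives $4D<2D+2E$, that is,
\begin{equation}\label{DE}
0\le D<E .
\end{equation}
Replacing the argument $x_j$ of $J_0$ by a polynomial $P\in S[z,u]$
multiplies $J_0$ by $\partial P/\partial x_j$. So (\ref{jac}) also gives
\begin{equation}\label{der}
\delta(\partial P/\partial x_j)\le\delta(P)+2E .
\end{equation}

\smallskip

{\it Step 3: the denominator of $\hat f$.}
Choose a non-zero form $\sigma\in\langle z,u\rangle$ such that $\delta=E$
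on all the forms in $\langle z,u\rangle$ not proportional to $\sigma$.
Write
$$\hat f=\sigma^hP/Q,$$
where $P\in S[z,u]$ is not divisible by $\sigma$, and $Q\in S$ is coprime
to $P$ and divides a power of $\Pi$. Both $P$ and $Q$ are homogeneous in
$x_1,\dots,x_r$. We write $\deg_S$ for the degree in these variables.
Since $\ord f<0$, we have $\deg_SP<\deg_SQ$. Put $l=\deg_{z,u}P$. Put
$h_i=h$ if $\sigma$ is proportional to $s_i$, and $h_i=0$ otherwise. We
claim that
\begin{equation}\label{Q}
Q^d\quad\text{divides}\quad\prod_{i=1}^np_i^{2(l+h_i)} .
\end{equation}

Indeed, the $p_i$ are pairwise coprime in $S$, so a prime factor $\pi$ of
$Q$ divides exactly one $p_i$, say with multiplicity $\mu$. Extend the
$\pi$-adic valuation of $\Frac S$ to the monomial valuation $\nu$ of
$(\Frac S)[s_i,t_i]$ with $\nu(s_i)=2\mu/d$ and $\nu(t_i)=0$. By Lemma
\ref{poles}, $\nu(\hat f)\ge0$. We have $\nu(\sigma^h)=2\mu h_i/d$, and
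$\nu(P)\le2\mu l/d$ because $\pi$ does not divide $P$. Thus
$\nu(Q)\le2\mu(l+h_i)/d$, which proves (\ref{Q}).

\smallskip

{\it Step 4: conclusion.}
Put $\rho=\frac2d\,(nl+\sum_ih_i)$. From (\ref{Q}), (\ref{DE}) and
$\delta(\hat f)=0$ we get
$$\deg_SP<\deg_SQ\le b\rho,\qquad
\delta(P)\le\delta(Q)\le\rho D\le\rho E .$$
Regard $P$ as a form in $x_1,\dots,x_r$. One of its coefficients
$P_0\in k[z,u]$ is not divisible by $\sigma$. Then $P_0$ is a constant
times a product of $l$ linear forms not proportional to $\sigma$, and so
$\delta(P_0)=lE$. On the other hand, up to a constant factor $P_0$ is a
partial derivative of $P$ of order $\deg_SP$. By (\ref{der}),
$$lE\le\delta(P)+2E\deg_SP<(2b+1)\rho E .$$
Together with (\ref{hyp}) this yields $(n+1)l<nl+\sum_ih_i$, that is,
$l<\sum_ih_i$. Hence $\sigma$ is proportional to one of the $s_i$, and
$h>l$.
\end{proof}

By a \emph{symmetry} of $C$ we mean a ring automorphism which preserves
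$k$, $\langle x_1,\dots,x_r\rangle$ and $\langle z,u\rangle$, and permutes
the pairs of lines $(kp_i,ks_i)$. It may act non-trivially on $k$. A
symmetry preserves both gradings, and so commutes with taking principal
parts. We call an action of a group by symmetries \emph{admissible} if no
index $i$ is fixed by the whole group.

\begin{prop}\label{sym}
Suppose that a group $G$ acts admissibly on $C$.

(a) Let $W\subset C$ be a finite dimensional $G$-stable subspace. If each
element of $W$ is annihilated by some non-zero locally nilpotent
derivation of $C$, then $\ord f\ge0$ for all non-zero $f\in W$.

(b) No coordinate system of $C$ spans a $G$-stable subspace.

(c) In the basic case, let $B'$ be a second such ring, built from $n'$
lines and also carrying an admissible $G$-action. If the $k$-algebras $B$
and $B'$ are equivariantly isomorphic, then $n=n'$.
\end{prop}

\begin{proof}
(a) Suppose that the least weight occurring in elements of $W$ is
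negative. Let $l$ be the highest degree occurring in this weight, and let
$\hat W\neq0$ be the projection of $W$ to the corresponding bihomogeneous
component. This space is $G$-stable, and its non-zero elements are
principal parts of elements of $W$. By Proposition \ref{key}, $\hat W$ is
the union of its $n$ subspaces
$$\hat W_i=\{g\in\hat W:\ s_i^{\lfloor l/2\rfloor+1}\text{ divides }g\}.$$
As $k$ is infinite, $\hat W=\hat W_i$ for some $i$. Since
$\hat W_i\cap\hat W_j=0$ for $j\ne i$, this index is unique. It is
therefore fixed by $G$, a contradiction.

(b) A linear form in the coordinates is annihilated by a non-zero
constant vector field. If the span were $G$-stable, then by (a) we would
have $\ord\ge0$ on the coordinates, and hence on all of $C$. But
$\ord\zeta_1<0$.

(c) Identify $B$ with $B'$, and mark the data of $B'$ with primes. The
functions $\ord$ and $\ord'$ are two $G$-invariant valuations on this
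ring, with integer values. A constant vector field in $z',u'$, multiplied
by a high power of $\Pi'$, is a locally nilpotent derivation of $B'$. So
(a) applies to the subspaces $\langle x',y'\rangle$ and
$\langle z',u'\rangle$ of $B$, and $\ord\ge0$ on $k[x',y',z',u']$.

Put $\gamma=\min(\ord x',\ord y')$. At most one index $i$ has
$\ord p_i'>\gamma$, and such an index would be fixed by $G$. Hence
$\ord p_i'=\gamma$ for all $i$. Any non-zero $f\in B'$ is a fraction
$P/\Pi'^{\,j}$, where all the monomials of $P\in k[x',y',z',u']$ have
degree at least $jn'+\ord'f$ in $x',y'$. It follows that
$$\ord f\ge\gamma\ord'f .$$
Taking $f=\zeta_1$ we see that $\gamma\ge1$. In the same way,
$\ord'f\ge\gamma'\ord f$ for an integer $\gamma'\ge1$. For $f=p_1'$ the
last inequality reads $1\ge\gamma\gamma'$. Therefore $\gamma=\gamma'=1$
and $\ord=\ord'$.

Passing to the associated graded rings, we get an isomorphism
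$B\simeq B'$ which preserves the weights. The corresponding
$\mathbb G_m$-action on $\Spec B$ has a unique fixed point, with cotangent
weights $1,1,-e_1,-e_2$. Their sum is $2-2n$, and so $n=n'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{groups}]
Let $G$ act linearly on $S=\C[x_1,\dots,x_r]$. We first choose $x,y$ as
in Notation \ref{n2} so that the plane $\langle x,y\rangle$ is $G$-stable
and $G$ does not act on it by scalars. In case $(i)$ we take the basic
case.

In case $(ii)$, the character $\chi$ factors through a group acting
faithfully on the function field of $\mathbb P^{r-1}$. By Hilbert's
Theorem 90 there are coprime forms $\varphi,\psi$ of the same degree such
that $\varphi/\psi$ is a semi-invariant with character $\chi$. Then
$\varphi$ and $\psi$ are semi-invariants with different characters.
Choose the basis $x_1,\dots,x_r$ and further linear forms
$x_1',\dots,x_r'$ in general position, and put
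$$x=\varphi\prod_{g\in G}g(x_1\cdots x_r),\qquad
y=\psi\prod_{g\in G}g(x_1'\cdots x_r').$$
These forms are coprime and have the required properties.

Let $G$ act on $\langle z,u\rangle$ so that the linear map
$\iota:x\mapsto z,\ y\mapsto u$ is equivariant. Let $H\ne G$ be the
subgroup acting on $\langle x,y\rangle$ by scalars. For a general basis
$(p,q)$ of this plane, the line $\C p$ has stabilizer $H$. Take the bases
$(gp,gq)$, where $g$ runs over representatives of $G/H$. Repeating this
for two or more general choices of $(p,q)$, we get bases $(p_i,q_i)$,
$i=1,\dots,n$, where $n\ge3$ is as large as we please. Put
$(s_i,t_i)=(\iota p_i,\iota q_i)$, and choose
$d\equiv1\pmod{m|G|}$ satisfying (\ref{hyp}).

An element of $G$ takes $(p_i,q_i,s_i,t_i)$ to
$\lambda\cdot(p_j,q_j,s_j,t_j)$ for some $j$ and some $\lambda$ with
$\lambda^{|G|}=1$. By (\ref{xieta}) it takes $(\xi_i,\eta_i)$ to
$(\xi_j,\eta_j)$. Let $\Z/m\Z$ act trivially on $S$, and on
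$\langle z,u\rangle$ by multiplication by the $m$th roots of unity. It
multiplies $\xi_i$ and $\eta_i$ by the same roots. Thus $G\times\Z/m\Z$
preserves $B$, and acts faithfully by symmetries on
$C\simeq\C^{[r+2]}$.

The action of $G$ is admissible, so it is not linearizable by Proposition
\ref{sym}(b). Composing an admissible action with an automorphism of the
group gives an admissible action. Hence in case $(i)$ different values of
$n$ give non-conjugate subgroups, by Proposition \ref{sym}(c).
\end{proof}

\begin{exa}
Let $\omega$ be a primitive cube root of unity. In the basic case take
$n=3$, $d=24$ and
$$p_i=x+\omega^iy,\qquad q_i=x,\qquad s_i=z+\omega^iu,\qquad t_i=z .$$
The substitution $(x,y,z,u)\mapsto(x,\omega y,z,\omega u)$ permutes these
data cyclically. It defines a non-linearizable automorphism of order $3$
of $\Spec B\simeq\A^4_\C$.
\end{exa}

\begin{proof}[Proof of Theorem \ref{forms}]
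Write $L=k(\alpha)$. For $j\ge2$, let $\lambda_1,\dots,\lambda_n$ be the
conjugates of $\alpha+1,\dots,\alpha+j$. Comparing traces, we see that
there are $n=j\,[L:k]$ of them. Put $r=N-2$ and
$$x=x_1^{r-1},\qquad y=x_2\cdots x_r,$$
$$p_i=x-\lambda_iy,\qquad q_i=y,\qquad s_i=z-\lambda_iu,\qquad t_i=u .$$
Choose $d$ as in (\ref{hyp}), and form the ring $C$ over $L$. The group
$\Gal(L/k)$ acts on the coefficients and preserves $C$. Its ring of
invariants $C_0$ satisfies $C_0\otimes_kL=C\simeq L^{[N]}$ by Galois
descent. We take $X=\Spec C_0$.

Let $k'\supseteq k$ be a field into which $L$ does not embed over $k$,
and embed $L$ in an algebraic closure $\bar k'$. Then
$C_0\otimes_k\bar k'$ is the ring $C$ formed over $\bar k'$. Each
$\lambda_i$ generates $L$, so none of them lies in $k'$. Thus
$\Gal(\bar k'/k')$ acts admissibly. By Proposition \ref{sym}(b), no
coordinate system is defined over $k'$. Finally, for $N=4$ Proposition
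\ref{sym}(c), applied over $\bar k$, shows that different values of $j$
give non-isomorphic $k$-varieties.
\end{proof}

To obtain reflections we extract a root of $y$ and rescale one coordinate
along the ramification divisor.

\begin{proof}[Proof of Theorem \ref{refl}]
Let $\omega$ be a primitive $m$th root of unity. The proof of Theorem
\ref{groups}, in case $(i)$, provides a ring $B$ with an admissible action
of the cyclic group generated by
$$g:(x,y,z,u)\longmapsto(x,\omega y,z,\omega u).$$
None of the $p_i$ is proportional to $y$. So $O[\zeta]=O[z,u]$ for
$O=R_{(y)}$. By Lemma \ref{straight} we can choose the frame $\zeta$ in
Proposition \ref{triv} so that
\begin{equation}\label{mody}
z\equiv c\zeta_1,\qquad u\equiv c'\zeta_1+c''\zeta_2\pmod{yO[\zeta]},
\end{equation}
where $c,c',c''\in\C[x,x^{-1}]$ and $cc''\ne0$. Choose an integer
$a\equiv-1\pmod m$ which exceeds the degrees of $z,u$ as polynomials in
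$\zeta_1,\zeta_2$, and the degrees of $\zeta_1,\zeta_2$ as polynomials in
$z,u$. Adjoin an element $w$ with $w^a=y$, and put
$$\tilde B=\C[x,w,\zeta_1,\zeta_2],\qquad
A=\C[x,w,\zeta_1,w\zeta_2],\qquad \tilde O=\C[x,w]_{(w)} .$$
We extend $g$ to an automorphism of $\tilde B$ of order $m$ by
$g(w)=\omega^{-1}w$. By (\ref{mody}) and the choice of $a$, each of the
pairs $(z,wu)$ and $(\zeta_1,w\zeta_2)$ is polynomial over $\tilde O$ in
the other one. Therefore
$$A=\tilde B[w^{-1}]\cap\tilde O[\zeta_1,w\zeta_2]
=\tilde B[w^{-1}]\cap\tilde O[z,wu].$$
The elements $x$, $z$ and $wu$ are $g$-invariant. So $g$ preserves the
polynomial ring $A$, and acts trivially on $A/wA\subset\C(x)[z,wu]$. Its
fixed locus in $\Spec A=\A^4_\C$ is thus the hyperplane $w=0$.

Suppose that $g$ is linearizable on $A$. After diagonalizing, the fixed
locus is the zero set of one of the new coordinates, and the other three
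are invariant. So $A=\C[w,f_1,f_2,f_3]$ with $g(f_j)=f_j$. Give $w$ the
weight $1/a$. Then $A$ and $\tilde B$ are graded, $g$ preserves the
weights, and $B$ is the sum of the components of $\tilde B$ of integer
weight.

Since $\zeta_1\in A$, one of the $f_j$, say $f_1$, has a component of
negative weight. Let $f$ and $\partial$ be the components of least weight
of $f_1$ and of $\partial/\partial f_2$, respectively. Then $f$ is
$g$-invariant, and $\partial$ is a non-zero locally nilpotent derivation
of $A$ which annihilates $w$ and $f$. As $A[w^{-1}]=\tilde B[w^{-1}]$,
for a suitable large $j$ the derivation $w^j\partial$ preserves
$\tilde B$ and has integer weight. It restricts to a locally nilpotent
derivation of $B$, which is non-zero because $\tilde B$ is algebraic over
$B$. Its kernel contains the $g$-invariant element $f^a\in B$ of negative
weight. This contradicts Proposition \ref{sym}(a).
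\end{proof}

We return, finally, to flat families of affine planes.

\begin{cor}\label{dw}
For every $m\ge2$ there is a flat family of affine planes
$\Phi:X\to\Spec\C[x,v]$ which is not locally trivial in the Zariski
topology, but becomes trivial after the base change $v=w^m$.
\end{cor}

\begin{proof}
Let $A_0$ be the ring of $g$-invariants of the ring $A$ above, and put
$X=\Spec A_0$ and $v=w^m$. An eigenvector of $g$ with eigenvalue different
from $1$ vanishes on the fixed locus, and so is divisible by $w$. Hence
$$A=\bigoplus_{j=0}^{m-1}w^jA_0=A_0\otimes_{\C[v]}\C[w].$$
Thus the faithfully flat base change $v=w^m$ turns $\Phi=(x,v)$ into the
trivial family $\Spec A\to\Spec\C[x,w]$. It follows that $\Phi$ is flat
and that its fibers are reduced and isomorphic to $\A^2_\C$.

If $\Phi$ were locally trivial, it would be trivial by the
Bass--Connell--Wright Theorem \cite{BCW} (a locally trivial $\A^2$-bundle
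over an affine base is a vector bundle) and the Quillen--Suslin Theorem.
Then $A_0=\C[x,v,f_1,f_2]$, and $g$ would be linear in the coordinates
$x,w,f_1,f_2$ of $A$, which is impossible.
\end{proof}

\end{document}
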